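\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bounding torsion in class groups of number fields\\ by elliptic curves of small height}
\author{Claude}
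\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assume the Riemann hypothesis and the Birch--Swinnerton-Dyer conjecture for elliptic curves. We show that the $3$-torsion in the class group of a quadratic or cubic field of discriminant $D$ has order $O(|D|^{1/6+\eps})$, and that the $2$-torsion in the class group of a cubic or quartic field has order $O(|D|^{1/8+\eps})$. The same bounds hold over any fixed base field. They improve the exponent $1/4$ obtained under these hypotheses by Wong and by Shankar and Tsimerman. We also prove, unconditionally, that no principally polarized abelian variety can replace our elliptic curve so as to give an exponent below $1/6$ for $3$-torsion by the same argument.
\end{abstract}


\section{Introduction}

Fix a number field $F$ of degree $d$. For a finite extension $K$ of $F$, write $D_K$ for the absolute value of its discriminant over $\Q$ and $\Cl(K)$ for its class group. Unless stated otherwise, implied constants depend only on $F$ and on $\eps>0$.

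For fields of bounded degree one has $|\Cl(K)|\ll D_K^{1/2+\eps}$. It is conjectured \cite{BS,Duke} that $|\Cl(K)[\ell]|\ll D_K^{\eps}$ for each fixed prime $\ell$. We study the cases $\ell=3$ and $\ell=2$ under two standard hypotheses on an elliptic curve $E$ over $F$:

\begin{enumerate}
\item[(H1)] The completed $L$-function of $E$ is entire of order one, satisfies the expected functional equation, and has all its zeros on the line $\Re s=1$.
\item[(H2)] The Birch--Swinnerton-Dyer conjecture holds for $E$, including the finiteness of the Tate--Shafarevich group $\Sha(E)$ and the formula \eqref{eq:BSD} for the leading coefficient.
\end{enumerate}

Our two main theorems are conditional on these hypotheses, and they do not reach the conjectured bound $D_K^\eps$. Theorems~\ref{thm:rankzero} and~\ref{thm:limit} are unconditional.

\subsection*{Bounding the $3$-torsion of quadratic and cubic fields}

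\begin{theorem}
\label{thm:three}
Assume (H1) and (H2) for the elliptic curves over $F$ with $j$-invariant $0$. Then every extension $K/F$ of degree $2$ or $3$ satisfies
\[
|\Cl(K)[3]|\ll D_K^{\frac16+\eps}.
\]
\end{theorem}

For quadratic fields, the first exponents below $1/2$ are due to Pierce \cite{Pierce} and to Helfgott and Venkatesh \cite{HV}. Ellenberg and Venkatesh \cite{EV} reached $1/3$, and Chan and Koymans \cite{CK} lowered this to about $0.3193$. These results are unconditional; see \cite{FSW} for recent work on general $\ell$. Under the Riemann hypothesis and the Birch--Swinnerton-Dyer conjecture, Wong \cite{Wong} obtained the exponent $1/4$. Shankar and Tsimerman \cite{ST} obtained the conditional exponent $1/4$ for $m$-torsion with $m\leq 5$, in any fixed degree. For hyperelliptic curves over finite fields, Gillibert, Hallouin and Levin \cite[Theorem~1.3]{GHL} proved the analogue of the exponent $1/4$ unconditionally.

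The approach through integral points, followed in \cite{HV,GHL}, attaches to each $3$-torsion class of $\Q(\sqrt D)$ a point on one of the curves
\begin{equation}
\label{eq:mordell}
E_{D,z}:\ y^2=x^3+Dz^2,\qquad 0<z\ll |D|^{1/4}.
\end{equation}
A bound for the number of points on each curve therefore cannot give an exponent below $1/4$. Shankar and Tsimerman instead compare the class group with a Selmer group, and bound the latter by the Birch--Swinnerton-Dyer formula. They start from a fixed elliptic curve. For a quadratic field this amounts to using a quadratic twist, whose inverse period is about $|D|^{1/2}$ and whose Selmer group contains two copies of the torsion to be bounded.

We use their method with a different choice of curve. Up to a negligible index, the whole $3$-torsion lies in the Selmer group of \emph{each} of the curves \eqref{eq:mordell}. We may therefore keep only the smallest one, whose inverse period is about $|D|^{1/6}$. The individual ingredients are known. The link between these Selmer groups and class groups is classical \cite{Satge,BK}. The bound for $\Sha$ in terms of the period goes back to Lang \cite{Lang} and to Goldfeld and Szpiro \cite{GS}. What is new is the combination and the resulting exponents.

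The curves \eqref{eq:mordell} have complex multiplication, so (H2) is known for them in analytic rank zero. This gives the following statement.

\begin{theorem}
\label{thm:rankzero}
Let $D$ be the discriminant of a quadratic field, and let $z$ be a positive integer with $L(E_{D,z},1)\neq0$. Then, unconditionally,
\[
|\Cl(\Q(\sqrt D))[3]|\ll |Dz^2|^{\frac16+\eps}\,L(E_{D,z},1).
\]
\end{theorem}

For quadratic fields, the exponent $1/6$ thus also follows from two purely analytic assumptions: the Lindel\"of hypothesis, and the existence of a non-vanishing twist with $z\leq|D|^{o(1)}$.

\subsection*{Bounding the $2$-torsion of cubic and quartic fields}

\begin{theorem}
\label{thm:two}
Assume (H1) and (H2) for all elliptic curves over $F$. Then every extension $K/F$ of degree $3$ or $4$ satisfies
\[
|\Cl(K)[2]|\ll D_K^{\frac18+\eps}.
\]
\end{theorem}

Bhargava \emph{et al.} \cite{BSTTTZ} proved the exponent $0.2784\ldots$ unconditionally for cubic and quartic fields. Their proof counts integral points on about $D_K^{1/6}$ curves, so it gives the exponent $1/6$ at best. The same barrier appears as the factor $q^{g/3}$ in the bound for trigonal curves of \cite[Theorem~1.6]{GHL}. That paper uses the curves $y^2=f_\psi(x)$, where $f_\psi$ is the minimal polynomial of a generator $\psi$ of the cubic extension. We use the same curves over number fields, and again keep only the smallest.

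\subsection*{Counting fields of given discriminant}

\begin{corollary}
\label{cor:fields}
Assume (H1) and (H2) for all elliptic curves over $F$, and let $\dd$ be a nonzero ideal of $\OO_F$.
\begin{enumerate}
\item[(1)] There are $O(\Norm\dd^{1/6+\eps})$ cubic extensions of $F$ with relative discriminant $\dd$.
\item[(2)] There are $O(\Norm\dd^{7/24+\eps})$ quartic extensions of $F$ with relative discriminant $\dd$.
\item[(3)] Every elliptic curve $E/F$ of conductor $\dd$ satisfies $|\Sel_2(E)|\ll \Norm\dd^{1/8+\eps}$.
\end{enumerate}
\end{corollary}

For $F=\Q$, part (2) should be compared with the unconditional exponent $1/2$ of Kl\"uners \cite{Kl}. Part (3) involves only the conductor of $E$, although Szpiro's conjecture is not assumed.

\subsection*{The limit of the method}

One may hope to do better with abelian varieties of higher dimension. Let $M_D$ be the group $\F_3$, with Galois acting through the quadratic character of $\Q(\sqrt D)$. By Scholz reflection, the cohomology of $M_D$ and that of $M_D\otimes\mu_3$ both measure the $3$-torsion of $\Cl(\Q(\sqrt D))$. Suppose that $A[3]$ contains a direct sum of $k$ such modules. Then the exponent offered by the method is $h(A)/(k\log|D|)$, where $h(A)$ is the Faltings height of $A$ over $\Q$ (not the stable height). Our last result shows that this ratio is asymptotically at least $1/6$.

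\begin{theorem}
\label{thm:limit}
Let $D$ be the discriminant of a quadratic field, and let $A/\Q$ be a principally polarized abelian variety of dimension $g$. If $A[3]$ has a Galois submodule isomorphic to $M_D^{a}\oplus(M_D\otimes\mu_3)^{b}$, then
\[
h(A)\geq \frac{a+b}{6}\log|D|-c(g),
\]
where $c(g)$ depends only on $g$.
\end{theorem}

\subsection*{Structure of the paper}

Section~\ref{sec:selmer} bounds the Selmer groups of $y^2=f(x)$ in terms of the size of the roots of $f$. In Section~\ref{sec:class} we choose the curves and prove Theorems~\ref{thm:three}, \ref{thm:rankzero} and~\ref{thm:two} and Corollary~\ref{cor:fields}. Theorem~\ref{thm:limit} is proved in Section~\ref{sec:limit}.


\section{Selmer groups of elliptic curves of small height}
\label{sec:selmer}

Let $f\in\OO_F[x]$ be a monic separable cubic. Let $T\geq1$ be such that, under every embedding of $F$ into $\mathbb{C}$, all roots of $f$ have absolute value at most $T$. Let $E$ be the elliptic curve $y^2=f(x)$. Write $N_E$ and $\Delta_E$ for the absolute norms of its conductor and of its minimal discriminant. Then
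\begin{equation}
\label{eq:conductor}
N_E\leq\Delta_E\leq|\Norm_{F/\Q}(16\disc f)|\ll T^{6d}.
\end{equation}

\subsection{Periods}

Put $\omega=dx/2y$. At each finite place $v$, let $\omega_v$ be the invariant differential of a minimal equation, $c_v$ the Tamagawa number, and $|\cdot|_v$ the normalized absolute value. Set
\[
\Omega(E)=\prod_{v\text{ real}}\int_{E(F_v)}|\omega|\ \prod_{v\text{ complex}}\int_{E(F_v)}|\omega\wedge\bar\omega|\ \prod_{v\text{ finite}}\left|\frac{\omega}{\omega_v}\right|_v .
\]
Let $r$ be the order of vanishing of $L(E,s)$ at $s=1$, let $L^*(E)=L^{(r)}(E,1)/r!$, and let $R(E)$ be the regulator. Hypothesis (H2) says that $E(F)$ has rank $r$, that $\Sha(E)$ is finite, and that
\begin{equation}
\label{eq:BSD}
L^*(E)=\frac{\Omega(E)\,R(E)\,|\Sha(E)|\,\prod_v c_v}{\sqrt{D_F}\;|E(F)_{\mathrm{tors}}|^2}.
\end{equation}
Other normalizations of the archimedean measures change this formula by a constant depending only on $F$, which is harmless below.

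\begin{lemma}
\label{lem:period}
We have $\Omega(E)\gg T^{-d/2}$.
\end{lemma}

\begin{proof}
Let $v$ be finite. The equation $y^2=f(x)$ is integral at $v$, so $\omega_v=u\omega$ with $u$ integral at $v$. Hence $|\omega/\omega_v|_v\geq1$.

Let $v$ be real. For $x>T$ we have $0<f(x)\leq(2x)^3$, so
\[
\int_{E(F_v)}|\omega|\geq\int_T^\infty\frac{dx}{(2x)^{3/2}}\gg T^{-1/2}.
\]

Let $v$ be complex. For $|x|>T$ we have $|f(x)|\leq(2|x|)^3$. Integrating $1/|f|$ over this region gives
\[
\int_{E(F_v)}|\omega\wedge\bar\omega|\gg\int_T^\infty\frac{\rho\,d\rho}{\rho^3}=T^{-1}.
\]
The lemma follows on taking the product over all places.
\end{proof}

\subsection{The leading coefficient and the regulator}

\begin{lemma}
\label{lem:leading}
Assume (H1) for $E$, and suppose that $N_E\geq 16$. Then
\[
r\ll\frac{\log N_E}{\log\log N_E}\qquad\text{and}\qquad |L^*(E)|\ll N_E^{\eps}.
\]
\end{lemma}

\begin{proof}
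The first bound is due to Mestre \cite{Mestre}; see also \cite[Proposition~5.21]{IK}.

Fix $0<\delta<1/4$. Hypothesis (H1) implies the Lindel\"of hypothesis \cite[Corollary~5.20]{IK}. Together with the Phragm\'en--Lindel\"of principle, this gives $|L(E,s)|\ll_\delta N_E^{\delta}$ for $\Re s\geq1$ and $|s-1|\leq1/4$. In the disc $|s-1|\leq 1/4$ the functional equation gives $|L(E,s)|\ll N_E^{1-\Re s}|L(E,2-s)|$. Hence $|L(E,s)|\ll_\delta N_E^{2\delta}$ on the circle $|s-1|=\delta$. By Cauchy's inequality and the bound for $r$,
\[
|L^*(E)|\ll_\delta \delta^{-r}N_E^{2\delta}\ll_\delta N_E^{3\delta}.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:regulator}
Assume (H1) and (H2) for $E$, and suppose that $\Delta_E\leq N_E^{7d}$. If $N_E$ is large enough in terms of $F$, then $R(E)\geq1$.
\end{lemma}

\begin{proof}
We may assume that $r\geq1$. Hindry and Silverman \cite[Theorem~0.3]{HS} proved that, for curves over $F$ with $\log\Delta_E\leq\sigma\log N_E$, every non-torsion point $P\in E(F)$ satisfies $\langle P,P\rangle\geq c\log\Delta_E$. Here $\langle\,,\rangle$ is the N\'eron--Tate pairing, and $c>0$ depends only on $F$ and $\sigma$. We take $\sigma=7d$.

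By Minkowski's theorem, some non-torsion point satisfies $\langle P,P\rangle\leq rR(E)^{1/r}$. Therefore
\[
R(E)^{1/r}\geq\frac{c\log N_E}{r}\gg\log\log N_E
\]
by Lemma~\ref{lem:leading}.
\end{proof}

\subsection{Upper bound for Selmer groups}

\begin{theorem}
\label{thm:selmer}
Let $\ell\in\{2,3\}$ and $C\geq1$. Assume (H1) and (H2) for $E$, and suppose that $T\leq CN_E$. Then
\[
|\Sel_\ell(E)|\ll_C T^{\frac d2+\eps}.
\]
\end{theorem}

\begin{proof}
If $T$ is bounded there are only finitely many $f$, and each Selmer group is finite. So we may assume that $T$ is large in terms of $C$ and $F$. Then $N_E\geq T/C$ is large, and \eqref{eq:conductor} gives $\Delta_E\leq N_E^{7d}$. Thus $R(E)\geq1$ by Lemma~\ref{lem:regulator}.

The order of $E(F)_{\mathrm{tors}}$ is bounded in terms of $d$ by \cite{Merel}, and each $c_v$ is at least $1$. Formula \eqref{eq:BSD} and Lemmas~\ref{lem:period} and~\ref{lem:leading} now give
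\[
|\Sha(E)|\ll\frac{|L^*(E)|}{\Omega(E)}\ll N_E^{\eps}\,T^{d/2}.
\]
The descent sequence gives $|\Sel_\ell(E)|\leq\ell^{r+2}|\Sha(E)|$, and $\ell^r\ll N_E^\eps$ by Lemma~\ref{lem:leading}. Since $N_E\ll T^{6d}$, the theorem follows on rescaling $\eps$.
\end{proof}

For a nonzero ideal $\nn$ of $\OO_F$, let $G_\nn$ be the Galois group of the maximal extension of $F$ unramified at the finite places not dividing $6\nn$. We shall use the divisor bound: for fixed $c$, one has $c^{\#\{v\mid\nn\}}\ll\Norm\nn^\eps$. Combined with class field theory, it gives
\begin{equation}
\label{eq:trivial}
|H^1(G_\nn,\F_\ell)|\ll\Norm\nn^\eps\qquad(\ell=2,3).
\end{equation}
The next lemma is unconditional.

\begin{lemma}
\label{lem:descent}
Let $\ell\in\{2,3\}$, and let $M$ be a Galois submodule of $E[\ell]$. If every prime of bad reduction of $E$ divides $6\nn$, then
\[
|H^1(G_\nn,M)|\ll\Norm\nn^\eps\,|\Sel_\ell(E)|.
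\]
\end{lemma}

\begin{proof}
The kernel of $H^1(G_\nn,M)\to H^1(G_\nn,E[\ell])$ is a quotient of $H^0(G_\nn,E[\ell]/M)$, so its order is at most $\ell^2$. We may therefore take $M=E[\ell]$.

Let $S$ consist of the archimedean places and the places dividing $6\nn$. At $v\notin S$, the image of the local Kummer map is the group of unramified classes. Hence the kernel of
\[
H^1(G_\nn,E[\ell])\longrightarrow\prod_{v\in S}H^1(F_v,E[\ell])
\]
is contained in $\Sel_\ell(E)$. Each factor on the right has order at most $\ell^{4+2d}$. This is clear at the archimedean places, and at the finite places it follows from local duality and the local Euler characteristic formula. The divisor bound finishes the proof.
\end{proof}


\section{Applications to class groups}
\label{sec:class}

\subsection{Choosing the elliptic curve}

\begin{lemma}
\label{lem:generator}
Let $L/F$ have degree $n\in\{2,3\}$. Then $L=F(\psi)$ for some $\psi\in\OO_L$ whose complex conjugates all have absolute value $\ll D_L^{1/(2d(n-1))}$.
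\end{lemma}

\begin{proof}
Give $L\otimes_\Q\mathbb{R}$ the norm equal to the maximum of the absolute values under all complex embeddings. Let $\lambda_1\leq\dots\leq\lambda_{nd}$ be the successive minima of $\OO_L$. A nonzero algebraic integer has a conjugate of absolute value at least $1$, so $\lambda_1\geq1$. By Minkowski's second theorem,
\[
\lambda_{d+1}^{(n-1)d}\leq\lambda_1\cdots\lambda_{nd}\ll D_L^{1/2}.
\]
There are $d+1$ elements of $\OO_L$ of norm at most $\lambda_{d+1}$ that are linearly independent over $\Q$. One of them lies outside $F$, and it generates $L$ because $n$ is prime.
\end{proof}

We attach a Galois module $M_L$ to each quadratic or cubic extension $L/F$.
\begin{itemize}
\item If $L/F$ is quadratic, $M_L$ is $\F_3$ with the action of the quadratic character of $L/F$.
\item If $L/F$ is cubic, $M_L$ is the plane over $\F_2$ whose three nonzero vectors are permuted as the three $F$-embeddings of $L$.
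\end{itemize}

\begin{proposition}
\label{prop:main}
Let $L/F$ be quadratic or cubic, and unramified at the finite places not dividing $6\nn$. Assume (H1) and (H2); when $L/F$ is quadratic, assume them only for curves with $j$-invariant $0$. Then
\[
|H^1(G_\nn,M_L)|\ll
\begin{cases}
\Norm\nn^{\eps}\,D_L^{1/6}&\text{if $L/F$ is quadratic,}\\
\Norm\nn^{\eps}\,D_L^{1/8}&\text{if $L/F$ is cubic.}
\end{cases}
\]
\end{proposition}

\begin{proof}
Take $\psi$ as in Lemma~\ref{lem:generator}.

Suppose that $L/F$ is quadratic, and let $\psi'$ be the conjugate of $\psi$ over $F$. Put $\beta=(\psi-\psi')^2\in\OO_F$, so that $L=F(\sqrt\beta)$. All conjugates of $\beta$ have absolute value $\ll D_L^{1/d}$. Take $\ell=3$ and $f=x^3+\beta$. We may choose
\[
T\asymp D_L^{1/(3d)},\qquad\text{so that}\qquad T^{d/2}\asymp D_L^{1/6}.
\]
The points $(0,\pm\sqrt\beta)$ of $E:y^2=f(x)$ have order $3$, and they generate a submodule of $E[3]$ isomorphic to $M_L$.

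Suppose that $L/F$ is cubic. Take $\ell=2$, and let $f$ be the minimal polynomial of $\psi$ over $F$. We may choose
\[
T\asymp D_L^{1/(4d)},\qquad\text{so that}\qquad T^{d/2}\asymp D_L^{1/8}.
\]
Here $E[2]\cong M_L$.

In both cases $L$ embeds in $F(E[\ell])$. So every prime $v\nmid6$ that ramifies in $L$ is a prime of bad reduction of $E$. Such a prime is tamely ramified in $L$, and its exponent in the relative discriminant $\dd_{L/F}$ is at most $2$. The primes dividing $6$ contribute a bounded factor to $\Norm\dd_{L/F}$. Therefore
\[
D_L\ll N_E^2\qquad\text{and}\qquad D_L\ll\Norm\nn^2 .
\]
The first inequality gives $T\ll N_E$, so Theorem~\ref{thm:selmer} applies.

Put $\nn'=(\disc f)\,\nn$. Inflation embeds $H^1(G_\nn,M_L)$ in $H^1(G_{\nn'},M_L)$. By Lemma~\ref{lem:descent} and Theorem~\ref{thm:selmer},
\[
|H^1(G_\nn,M_L)|\ll(\Norm\nn')^{\eps}\,T^{\frac d2+\eps}.
\]
By \eqref{eq:conductor} and the inequality $D_L\ll\Norm\nn^2$, both $T$ and $\Norm\nn'$ are $O(\Norm\nn^{5})$. Rescaling $\eps$ gives the result.
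\end{proof}

\subsection{Proofs of Theorems~\ref{thm:three}, \ref{thm:rankzero} and~\ref{thm:two}}

Let $K/F$ have degree $n$ and relative discriminant $\dd$. Let $P=\F_\ell^n$ be the permutation module on the $F$-embeddings of $K$. By class field theory, $\Hom(\Cl(K),\F_\ell)$ is a group of unramified characters of the absolute Galois group of $K$. Shapiro's lemma embeds it in $H^1(G_\dd,P)$. So if $P$ has a Galois-stable filtration with successive quotients $P_i$, then
\begin{equation}
\label{eq:devissage}
|\Cl(K)[\ell]|\leq\prod_i|H^1(G_\dd,P_i)|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $\ell=3$. If $n=2$, then $P$ is the sum of the trivial character and the sign character of $S_2$. If $n=3$, filter $P$ by the constant vectors and the vectors with coordinate sum zero. The successive quotients are the trivial character, the sign character of $S_3$, and the trivial character.

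The sign character is either trivial on $G_\dd$, or is $M_L$ for a quadratic extension $L/F$ unramified at the finite places not dividing $\dd$. In the second case $D_L\ll\Norm\dd\leq D_K$. The theorem follows from \eqref{eq:devissage}, \eqref{eq:trivial} and Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankzero}]
Take $F=\Q$, $E=E_{D,z}$ and $T=|Dz^2|^{1/3}$. Burungale and Flach \cite{BF}, completing work of Coates--Wiles and Rubin, proved (H2) for every elliptic curve over $\Q$ with complex multiplication and $L(E,1)\neq0$. So $r=0$ and $R(E)=1$, and Lemma~\ref{lem:period} gives
\[
|\Sel_3(E)|\leq9\,|\Sha(E)|\ll|Dz^2|^{1/6}L(E,1).
\]
The points $(0,\pm z\sqrt D)$ generate a copy of $M_{\Q(\sqrt D)}$ in $E[3]$. Apply Lemma~\ref{lem:descent} with $\nn=(Dz)$, and conclude by inflation, \eqref{eq:devissage} and \eqref{eq:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
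Take $\ell=2$. If $n=3$, then $P=\F_2\oplus M_K$, and we conclude by \eqref{eq:devissage}, \eqref{eq:trivial} and Proposition~\ref{prop:main}.

Let $n=4$, and again filter $P$ by the constant vectors and the vectors with coordinate sum zero. The successive quotients are $\F_2$, $V$ and $\F_2$, where $V$ is a plane. The nonzero vectors of $V$ correspond to the three partitions of the four embeddings into two pairs.

If $G_\dd$ fixes one of these vectors, then $V$ is an extension of trivial modules, and \eqref{eq:trivial} suffices. Otherwise $V=M_L$, where $L$ is the cubic resolvent of $K/F$. We claim that
\begin{equation}
\label{eq:resolvent}
D_L\ll D_K.
\end{equation}
Indeed, at a ramified prime $v\nmid 6$, inertia is generated by a transposition, a double transposition, a $3$-cycle or a $4$-cycle. The exponent of $v$ in $\dd$ is then $1,2,2,3$ respectively, and its exponent in $\dd_{L/F}$ is $1,0,2,1$. The primes dividing $6$ contribute a bounded factor. This proves \eqref{eq:resolvent}, and Proposition~\ref{prop:main} finishes the proof.
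\end{proof}

\subsection{Proof of Corollary~\ref{cor:fields}}

\begin{proof}
Let $M\rtimes H$ be a finite group with $M$ abelian. The lifts to $M\rtimes H$ of a given homomorphism $G_\dd\to H$ correspond to $1$-cocycles with values in $M$. So there are at most $|M|\cdot|H^1(G_\dd,M)|$ of them.

(1) Write $S_3=\F_3\rtimes\{\pm1\}$. By \eqref{eq:trivial}, there are $O(\Norm\dd^\eps)$ homomorphisms $G_\dd\to\{\pm1\}$. Each nontrivial one cuts out a quadratic extension $L$ with $D_L\ll\Norm\dd$. By Proposition~\ref{prop:main} and \eqref{eq:trivial},
\begin{equation}
\label{eq:S3}
|\Hom(G_\dd,S_3)|\ll\Norm\dd^{1/6+\eps}.
\end{equation}
Every cubic extension of discriminant $\dd$ comes from such a homomorphism.

(2) Write $S_4=\F_2^2\rtimes S_3$. A quartic extension of discriminant $\dd$ gives a homomorphism $G_\dd\to S_4$. By \eqref{eq:S3}, there are $O(\Norm\dd^{1/6+\eps})$ possibilities for its projection to $S_3$. If the projection is intransitive, it has $O(\Norm\dd^\eps)$ lifts by \eqref{eq:trivial}. If it is transitive, it has $O(\Norm\dd^{1/8+\eps})$ lifts by \eqref{eq:resolvent} and Proposition~\ref{prop:main}. Finally, $\frac16+\frac18=\frac7{24}$.

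(3) We have $\Sel_2(E)\subset H^1(G_\dd,E[2])$. If $E(F)[2]\neq0$, use \eqref{eq:trivial}. Otherwise $E[2]=M_L$ for a cubic extension $L/F$. At a prime $v\nmid 6$ of multiplicative reduction, inertia acts unipotently on $E[2]$, so the exponent of $v$ in $\dd_{L/F}$ is at most $1$. At a prime $v\nmid6$ of additive reduction it is at most $2$. Hence $D_L\ll\Norm\dd$, and Proposition~\ref{prop:main} applies.
\end{proof}


\section{A lower bound for the height}
\label{sec:limit}

Let $A/\Q$ be a principally polarized abelian variety of dimension $g$, and let $h_{\mathrm{st}}(A)$ be its stable Faltings height. Then
\begin{equation}
\label{eq:basechange}
h(A)=h_{\mathrm{st}}(A)+\sum_p\kappa_p\log p,
\end{equation}
where $\kappa_p\geq0$ is the base change conductor of $A$ at $p$. The stable height is bounded below in terms of $g$ \cite{Faltings}.

If $p>2g+1$, then $A$ is tamely ramified at $p$. For such $p$ we use the following description, due to Halle and Nicaise \cite{HN}. Let $j_1,\dots,j_g\in[0,1)$ be the jumps of Edixhoven's filtration on the N\'eron model at $p$, counted with multiplicity. Then $\kappa_p=j_1+\dots+j_g$, and a generator $\sigma$ of tame inertia acts on the Tate module $T_3A$ with characteristic polynomial
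\begin{equation}
\label{eq:charpoly}
Q(X)=\prod_{k=1}^g(X-e^{2\pi ij_k})(X-e^{-2\pi ij_k}).
\end{equation}
This polynomial is a product of cyclotomic polynomials.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $p>2g+1$ be a prime dividing $D$; in particular $p\geq 5$. Then $\sigma$ acts as $-1$ on both $M_D$ and $M_D\otimes\mu_3$. So the kernel of $\sigma+1$ on $A[3]$ has dimension at least $a+b$.

Choose a filtration of $T_3A$ by saturated $\sigma$-stable submodules whose successive quotients become irreducible over $\Q_3$. On each quotient, $\sigma$ acts as a root of unity $\zeta$. Since $\Z_3[\zeta]$ is a discrete valuation ring, the quotient is free of rank one over it. The kernel of $\sigma+1$ on its reduction modulo $3$ therefore has dimension $1$ if $-\zeta$ has $3$-power order, and dimension $0$ otherwise.

The cyclotomic polynomials $\Phi_{2\cdot3^m}$ are irreducible over $\Q_3$. If $n_m$ denotes the multiplicity of $\Phi_{2\cdot3^m}$ in $Q$, it follows that
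\[
a+b\leq\sum_{m\geq0}n_m.
\]

For a complex root of unity $\zeta$, put $\|\zeta\|=|\arg\zeta|/2\pi\in[0,\frac12]$. By \eqref{eq:charpoly},
\[
\kappa_p\geq\frac12\sum_{Q(\zeta)=0}\|\zeta\|,
\]
where roots are counted with multiplicity. Each factor $\Phi_2$ contributes $\frac14$ to the right-hand side. For $m\geq1$, the factor $\Phi_{2\cdot3^m}$ has the two roots $-e^{\pm2\pi i/3^m}$, so it contributes at least $\frac12-3^{-m}\geq\frac16$. Hence $\kappa_p\geq(a+b)/6$.

Since $D$ is a fundamental discriminant, the sum of $\log p$ over the primes $p>2g+1$ dividing $D$ is $\log|D|-O_g(1)$. As $a+b\leq2g$, the theorem follows from \eqref{eq:basechange}.
\end{proof}

\begin{remark}
The two smallest contributions in this proof correspond to the two exponents discussed in the introduction. The factor $\Phi_2$ gives $1/4$, and it is the one that occurs for quadratic twists of a fixed curve. The factor $\Phi_6$ gives $1/6$, and it is the one that occurs for $y^2=x^3+D$.
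\end{remark}


\end{document}
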